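# Viscous vortex pairs near and at the diffusive time scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** The planar Navier–Stokes flow issued from two point vortices is known to stay within $O(\nu t)$ of two Lamb–Oseen vortices for $t\le\nu^{-1+\delta}$, $\delta>0$. We prove the same estimate for $t\le c/(\nu\log(1/\nu))$, with the phase given by a Gevrey series and with constants that stay bounded as the total circulation tends to zero. For the dipole we prove the estimate on the full diffusive scale $t\le c/\nu$.

## 1. Introduction

Let $w$ solve
$$\partial_tw+u\cdot\nabla w=\nu\Delta w,\qquad u=K*w,\quad K(x)=\frac{x^\perp}{2\pi|x|^2},\qquad w(0)=\Gamma_1\delta_{z_1}+\Gamma_2\delta_{z_2}.$$
By scaling and symmetry we take $\Gamma_1=1$, $0<|\Gamma_2|\le1$ and $z_i=\kappa_ie_1/2$, where $\kappa_1=-\kappa_2=1$. Put $\Gamma=\Gamma_1+\Gamma_2$, and let $\mathcal R_\theta$ be the flow of
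$$X(x)=(\Gamma x-\Gamma_1z_1-\Gamma_2z_2)^\perp .$$
This is the rotation by the angle $\Gamma\theta$ about the centre of vorticity, or a translation if $\Gamma=0$. The point vortex trajectories are $\mathcal R_{t/2\pi}z_i$.

Write $\varepsilon=\sqrt{\nu t}$, $G(\xi)=\frac1{4\pi}e^{-|\xi|^2/4}$ and $G_\varepsilon=\varepsilon^{-2}G(\cdot/\varepsilon)$. We ask for how long
$$\Big\|w(t)-\sum_{i=1}^2\Gamma_i\,G_\varepsilon(\cdot-\mathcal R_{\theta(t)}z_i)\Big\|_{L^1}\le C\nu t \tag{$*$}$$
holds with $C$ independent of $\nu$.

### Known results

Gallay [Ga] proved $(*)$ on bounded time intervals. Dolce and Gallay [DG] reached $t\le\nu^{-1+\delta}$, for any $\delta>0$, when $\Gamma=0$. Zhang and Zhang [ZZ] reached the same time for $\Gamma\ne0$, with $\dot\theta$ a polynomial in $\varepsilon$. Their constant depends on $\delta$ and may blow up as $\Gamma\to0$.

Dolce and Donati [DD] obtained this time scale for polygonal configurations. They point out that the method requires $\varepsilon$ to be smaller than a power of $\nu$, and that the diffusive scale calls for new ideas even for the dipole. I know of no longer time scale for a vortex pair.

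### New results

**Theorem 1 (all pairs).** Let $0<\gamma\le|\Gamma_2|\le1$. There are $c,C>0$ depending only on $\gamma$, and real numbers $b_k$ depending only on $\Gamma_2$, with
$$b_0=\tfrac1{2\pi},\qquad b_1=b_2=0,\qquad |b_k|\le C^{k}k^{k/2},$$
such that for $0<\nu\le c$ the estimate $(*)$ holds for
$$0<t\le\frac{c}{\nu\log(1/\nu)}.$$
The phase $\theta=\theta_\nu$ is given by $\theta_\nu(0)=0$ and
$$\dot\theta_\nu(t)=\sum_{0\le k\le\lceil\log(1/\nu)\rceil}b_k(\nu t)^{k/2}.$$

**Theorem 2 (the dipole).** Let $\Gamma_2=-1$. There are absolute constants $c,C>0$ such that for $0<\nu\le c$ the estimate $(*)$ holds for
$$0<t\le c/\nu,$$
with a $C^1$ function $\theta$ satisfying $\theta(0+)=0$ and $|\dot\theta-\frac1{2\pi}|\le C(\nu t)^2$.

Theorem 1 contains the main theorem of [ZZ]; see the end of §5. Since $(*)$ is trivial when $\nu t\ge c$, Theorem 2 settles $(*)$ for the dipole at all times. For $\Gamma\neq0$ I do not remove the last logarithm, and I do not claim uniformity as $\Gamma_2\to0$.

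### Method and credit

For Theorem 1 we replace the finite expansions of earlier work by a convergent construction in action–angle variables, which has an exponentially small error. The radial profile obeys the diffusion equation averaged over streamlines, a classical idea [RY]. The non-averaged part of the diffusion is removed by a linear correction to the energy.

The stability argument uses Arnold's quadratic form with a truncated weight, following [GS1, GS2, DG]. It uses angular momentum to fix the distance between the vortices, as in [DD]. The Gevrey bounds come from an argument of Ramis–Sibuya type.

Theorem 2 needs no approximate solution. Symmetrization, used for uniqueness in [GGL], bounds the rate of energy loss, and a stability inequality then forces the core to be nearly Gaussian. Energy deficits are used in a related way for the Euler equations in [Me].

## 2. Preliminaries

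Constants depend only on $\gamma$, and $j$ is the index other than $i$. We use polar coordinates $(r,\vartheta)$ for $\xi$ and put $s=r^2/4$. The angular mean is $\operatorname{av}$, and $\partial_\vartheta^{-1}$ is the mean-zero angular primitive. We write $\Delta^{-1}$ for convolution with $\frac1{2\pi}\log|\cdot|$, and
$$\{a,b\}=\nabla^\perp a\cdot\nabla b,\qquad D=t\partial_t=\tfrac12\varepsilon\partial_\varepsilon,\qquad \mathcal L=\Delta+\tfrac12\xi\cdot\nabla+1,$$
$$v=\frac{1-e^{-s}}{8\pi s},\qquad W_0=\frac{2v}{G}=\frac{e^s-1}{s}.$$
Thus $K*G=v\xi^\perp$ and $W_0\nabla G+\Delta^{-1}\nabla G=0$. For a weight $W$ define
$$J_W[f]=\int Wf^2+\int f\Delta^{-1}f,$$
$$\mathfrak D_W[f]=\int W|\nabla f|^2+f\,\nabla W\cdot\nabla f+\big(\tfrac14\xi\cdot\nabla W-\tfrac12W-\tfrac12DW-1\big)f^2 .$$

We use three published facts.

**(K1)** ([GG]; [Ga, Lemmas 2.2–2.3, Theorem 2.4 and the estimate after it].) The solution is unique, and $w=\Gamma_1\rho_1+\Gamma_2\rho_2$. For $t>0$ the $\rho_i$ are smooth, rapidly decaying probability densities solving $\partial_t\rho_i+u\cdot\nabla\rho_i=\nu\Delta\rho_i$. For small $\nu$ and $t\le1$,
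$$\big\|\langle\xi\rangle^4\big(\varepsilon^2\rho_i(t,\mathcal R_{t/2\pi}z_i+\varepsilon\xi)-G\big)\big\|_{L^2}\le C\varepsilon^2 .$$

**(K2)** ([GS1, §2 and Theorem 4.2].) If $\int f=0$ and $\int\xi f=0$, then $J_{W_0}[f]\ge c\int W_0f^2$ and $\mathfrak D_{W_0}[f]\ge c\int W_0f^2$, on the natural domains of these forms.

**(K3)** ([GGL].) For every $a\ge0$, $\int(\rho_i(t)-a)_+\le\int(G_\varepsilon-a)_+$.

The comparison theorem in [GGL] gives (K3) with $G_\varepsilon$ replaced by the heat evolution of the symmetric decreasing rearrangement of $\rho_i(t')$, for $0<t'<t$. Jensen's inequality and the limit $t'\to0$ give the form stated.

### The moving frame

For a given $\theta(t)$ put $\Omega_i(t,\xi)=\varepsilon^2\rho_i(t,\mathcal R_{\theta(t)}(z_i+\varepsilon\xi))$. Then
$$(D-\mathcal L)\Omega_i+\nu^{-1}U_i[\Omega,\dot\theta]\cdot\nabla\Omega_i=0, \tag{2.1}$$
where
$$U_i[\Omega,\lambda]=\Gamma_iK*\Omega_i+\Gamma_j(K*\Omega_j)(\cdot+\kappa_ie_1/\varepsilon)-\varepsilon\lambda X_i,\qquad X_i=\kappa_i\Gamma_je_2+\varepsilon\Gamma\xi^\perp .$$

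The laws $\int xw=\sum\Gamma_iz_i$ and $\int|x|^2w=\sum\Gamma_i|z_i|^2+4\Gamma\nu t$ also hold for $w\circ\mathcal R_\theta$. Indeed, $\mathcal R_\theta$ either rotates about the centre of vorticity or translates orthogonally to $\int xw$. With $M_i=\int\xi_1\Omega_i$ and $I_i=\int r^2\Omega_i-4$, these laws read
$$\sum_i\Gamma_i\int\xi_2\Omega_i=0,\qquad M_i+\frac{\kappa_i\varepsilon}{2\Gamma_i}(\Gamma_1I_1+\Gamma_2I_2)=0. \tag{2.2}$$

For $k=\log|\cdot|$ or $k=K$ we have
$$\Big|\iint\big[k(e_1+\varepsilon(\xi-\xi'))-k(e_1)\big]g_1(\xi)g_2(\xi')\Big|\le C\varepsilon\|\langle\xi\rangle^4g_1\|_{L^2}\|\langle\xi\rangle^4g_2\|_{L^2}. \tag{2.3}$$
To see this, use $|k(e_1+z)-k(e_1)|\le C|z|+C|e_1+z|^{-1}1_{|e_1+z|\le1/2}$. As a function of $\xi-\xi'$, the last term has $L^1$ norm $C\varepsilon^{-2}$, and $\langle\xi\rangle\langle\xi'\rangle\ge c/\varepsilon$ on its support.

## 3. An approximation with exponentially small error

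Let $R$ be large, $\eta=\varepsilon R$ and $\mathcal N=e^{-R^2/100}$. This section does not involve $\nu$, and **all constants are independent of $R$**.

**Proposition 3.** There is $\eta_1>0$ such that for $0<\eta\le\eta_1$ there exist:

- probability densities $\Omega_i^a$, even in $\xi_2$ and satisfying (2.2), and a real number $\lambda=\lambda^R(\varepsilon)$;
- domains $\mathcal O_i$ with $B_{R/2}\subset\mathcal O_i\subset B_{2R}$, functions $A_i>0$ on $\mathcal O_i$, and functions $Y_i$ vanishing outside $\mathcal O_i$.

These functions are locally Lipschitz in $(\varepsilon,\xi)$. With $U_i^a=U_i[\Omega^a,\lambda]$, the following hold.

(a) $\lambda^R$ is holomorphic and bounded by $C$ for $|\varepsilon|\le\eta_1/R$, and
$$|\Omega_i^a|+|\nabla\Omega_i^a|+|D\Omega_i^a|+\varepsilon^{-2}|\Omega_i^a-G|\le Ce^{-r^2/5}.$$

(b) On $\mathcal O_i$ we have $|U_i^a+\Gamma_iA_i\nabla^\perp\Omega_i^a|\le C\mathcal N$ and $\{A_i,\Omega_i^a\}=0$. Moreover $|\int U_i^a\Omega_i^a|\le C\mathcal N$.

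(c) On $\mathcal O_i$,
$$|\log(A_i/W_0)|+|D\log A_i|+\langle\xi\rangle|\nabla\log(A_i/W_0)|\le C\eta^2\langle\xi\rangle^2 .$$

(d) $(D-\mathcal L)\Omega_i^a=\{Y_i,\Omega_i^a\}+g_{0,i}+\operatorname{div}g_{1,i}$, where
$$|g_{0,i}|+|g_{1,i}|\le C\mathcal Ne^{-r^2/20},\qquad |Y_i|+|\nabla Y_i|+|DY_i|\le C\eta^2\langle\xi\rangle^4 .$$

The proof occupies this section. We often drop the index $i$, and primes on radial functions denote $\partial_s$.

### 3.1. The system

We seek $\Omega^a=F\circ\Phi^{-1}$, where $\Phi=\mathrm{id}+\zeta$ maps circles to streamlines. The radial profile $F$ is defined from an unknown $p(s)$ by
$$y=\frac1s\int_0^sp,\qquad Z=s(1+y),\qquad m=1-e^{-Z},\qquad F=\frac{m'}{4\pi}.$$
Put $d\mathsf m=F\det\nabla\Phi\,d\xi$. Let $\chi$ be a smooth radial cutoff equal to $1$ on $B_R$ and supported in $B_{2R}$, with $0\le\chi\le1$ and $|\nabla\chi|\le C/R$. With a scalar unknown $\ell_i$, define
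$$u_i(\xi)=\int K(\Phi_i(\xi)-\Phi_i(\xi'))\,d\mathsf m_i(\xi'),$$
$$\Gamma_i\mathcal E_i(z)=\varepsilon\Gamma_j\int\big[K(\kappa_ie_1+\varepsilon(z-\Phi_j))-K(\kappa_ie_1)\big]\chi\,d\mathsf m_j-\frac{\varepsilon^2\Gamma}{2\pi}z^\perp-\ell_iX_i(z),$$
$$\mu=r^{-2}\operatorname{av}\big(\partial_\vartheta\Phi\cdot\partial_\vartheta\Phi-\Phi^\perp\cdot\partial_\vartheta\Phi\big).$$
The part of the last bracket that is linear in $\zeta$ equals $\partial_\vartheta(\xi^\perp\cdot\zeta)$. Hence $\mu$ is quadratic in $\zeta$.

With one more radial unknown $\beta$, we impose for each vortex
$$(1+\beta)\partial_\vartheta\Phi-v^{-1}(u+\chi\,\mathcal E\circ\Phi)=0, \tag{3.1}$$
$$r^{-2}\operatorname{av}(\Phi^\perp\cdot\partial_\vartheta\Phi)-1=0, \tag{3.2}$$
$$Dy+p-p'+p^2-\mu\big(p'-(1+p)^2\big)=0, \tag{3.3}$$
$$M_i+\frac{\kappa_i\varepsilon}{2\Gamma_i}(\Gamma_1I_1+\Gamma_2I_2)=0. \tag{3.4}$$
Here $M=\int\Phi\cdot e_1\,d\mathsf m$ and $I=\int\Phi\cdot\Phi\,d\mathsf m-4$. Equation (3.2) says that $\Phi(B_r)$ has area $\pi r^2$. Equation (3.3) is equivalent to the averaged diffusion equation
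$$Dm=(1+\mu)sm''+sm'. \tag{3.5}$$

### 3.2. Function spaces

Let $\varpi=(3+s)/(R^2+s)$. This weight is increasing and concave in $s$, and
$$R^{-2}\le\varpi\le\min(1,C\langle\xi\rangle^2R^{-2}),\qquad \varpi(s+a)\le(1+a/3)\varpi(s)\quad(a\ge0).$$
On $B_{2R}$ it is comparable to $\langle\xi\rangle^2R^{-2}$. We use the following complex Banach spaces.

- $\mathcal V$ consists of continuous vector fields that are $C^1$ off the origin, with norm $R^2|\zeta(0)|+\sup|\nabla\zeta|/\varpi$. Thus $|\zeta|\le C\langle\xi\rangle\varpi\|\zeta\|_{\mathcal V}$.
- $\mathcal V_+\subset\mathcal V$ consists of fields whose radial component is even in $\vartheta$ and whose angular component is odd. In $\mathcal V_-$ the parities are reversed.
- $\mathcal C$ consists of continuous functions of $s>0$, with norm $\sup|g|/\varpi$.
- $\mathcal B$ consists of functions with $\beta,s\beta'\in\mathcal C$.

The unknown $\mathbf U=(\zeta_i,\beta_i,p_i,\ell_i)_{i=1,2}$, with $\zeta_i\in\mathcal V_+$, has the norm
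$$\sum_i\Big(\|\zeta_i\|_{\mathcal V}+\|\partial_\vartheta\zeta_i\|_{\mathcal V}+\|\beta_i\|_{\mathcal B}+\|p_i\|_{\mathcal C}+\|p_i'\|_{\mathcal C}+R^2|\ell_i|\Big).$$
Let $\mathcal F(\eta,\mathbf U)$ denote the left sides of (3.1)–(3.4) without the term $Dy$. Its target is $(\mathcal V_-\times\mathcal B\times\mathcal C\times\mathbb C)^2$, where $\mathbb C$ has the norm $R^2|\cdot|$. Dot products are bilinear, so $K(z)=z^\perp/(2\pi z\cdot z)$ for complex $z$.

**Lemma 4.** For some $c_0>0$, $\mathcal F$ is holomorphic and bounded by $C$ on $\{|\eta|<c_0,\ \|\mathbf U\|<c_0\}$. Also $\mathcal F(\eta,0)=O(\eta^2)$.

*Proof.* We begin with $u$. Put $n=(\operatorname{cof}\nabla\Phi)\nabla F$. Then
$$\int n=0,\qquad \nabla u=\mathcal M\nabla\Phi,\qquad \mathcal M(\xi)=\int K(\Phi(\xi)-\Phi(\xi'))\otimes n(\xi')\,d\xi'.$$
For real $\mathbf U$ these identities follow by a change of variables, since $n\,d\xi$ is the pullback of $\nabla\Omega^a\,d\xi$. They extend to complex $\mathbf U$ by analytic continuation, in the sense of distributions. The definition of $F$ gives
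$$|F\det\nabla\Phi-G|+|n-\nabla G|\le CR^{-2}e^{-r^2/5}.$$

Let $k(\xi,\xi')=K(\Phi(\xi)-\Phi(\xi'))-K(\xi-\xi')$. From $|\nabla\zeta|\le c_0\varpi$ we get
$$|k|\le \frac{C\varpi(\xi)\langle\xi'\rangle^2}{|\xi-\xi'|},\qquad |k(\xi,\xi')-k(\xi,0)|\le \frac{C\varpi(\xi)|\xi'|}{r^2}\quad\text{if }|\xi'|\le r/2 .$$
The first bound gives $|u-v\xi^\perp|\le C\varpi\langle\xi\rangle^{-1}$.

Next write $\mathcal M-\nabla(v\xi^\perp)=\int k\otimes n+K*(n-\nabla G)$. Both $n$ and $n-\nabla G$ have zero integral, so for $r\ge1$ we may subtract from each kernel its value at $\xi'=0$. The second bound then gives $|\nabla(u-v\xi^\perp)|\le C\varpi\langle\xi\rangle^{-2}$. Hence $\|v^{-1}u-\xi^\perp\|_{\mathcal V}\le C$.

On $B_{2R}$ we have
$$|\mathcal E\circ\Phi|\le C(|\varepsilon|^2\langle\xi\rangle+|\ell|),\qquad |\nabla(\mathcal E\circ\Phi)|\le C(|\varepsilon|^2+|\ell|).$$
Therefore $\|v^{-1}\chi\,\mathcal E\circ\Phi\|_{\mathcal V}\le C(|\eta|^2+R^2|\ell|)$.

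The term $\beta\partial_\vartheta\Phi$ is bounded in $\mathcal V$ because $|\partial_\vartheta\Phi|\le Cr$. In (3.2) and in $\mu$ we may replace $\Phi$ by $\Phi-\Phi(0)$, which shows that both are bounded in $\mathcal B$. The bound for (3.3) follows. For (3.4) we have $|M|+|I|\le CR^{-2}$.

The parities follow from reflection symmetry. All expressions are pointwise holomorphic and bounded in norm, hence holomorphic. At $\mathbf U=0$ only the term containing $\mathcal E$ remains, and it is $O(\eta^2)$. ∎

### 3.3. The linearized system

Let $L_k$ be $\partial_{\mathbf U}\mathcal F(0,0)$ with $\frac k2y$ added to the third component.

**Lemma 5.** $L_k$ has a real right inverse, bounded uniformly in $k\ge0$ and $R$.

*Proof.* The two vortices decouple. Put $\mathcal T\zeta=\partial_\vartheta\zeta-\zeta^\perp$, which acts as $\partial_\vartheta$ on polar components, and put $\tilde\ell=\kappa_i\Gamma_j\ell/\Gamma_i$. Let $\delta F$ be the variation of $F$. For data $(h,a,g,b)$ of norm at most one we must solve
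$$\mathcal T\zeta+(\beta-\zeta\cdot\nabla\log v)\xi^\perp+v^{-1}K*(\zeta\cdot\nabla G-\delta F)+\tilde\ell\chi v^{-1}e_2=h, \tag{3.6}$$
$$2r^{-2}\operatorname{av}(\xi\cdot\zeta)=a,\qquad \tfrac k2y+p-p'=g,\qquad -\int\xi_1\,\zeta\cdot\nabla G=b .$$

*The profile.* Since $p=(sy)'$, the third equation is
$$(1+\tfrac k2)y-sy''-(2-s)y'=g .$$
The operator $s\partial_s^2+(2-s)\partial_s$ is the radial generator of the Ornstein–Uhlenbeck semigroup $P_\tau$ on $\mathbb R^4$. Take $y=\int_0^\infty e^{-(1+k/2)\tau}P_\tau g\,d\tau$.

As $P_\tau s\le s+2$, Jensen's inequality gives $P_\tau\varpi\le\frac53\varpi$. So $(1+\frac k2)|y|\le\frac53\varpi$. Because $y$ is bounded,
$$p(s)=\int_s^\infty e^{s-s'}(g-\tfrac k2y)(s')\,ds',$$
and therefore $|p|+|p'|\le C\varpi$.

*Reduction.* The field $\frac a2\xi$ produces the datum $a$. The field $be_1$ produces the datum $b$ and solves the homogeneous equation (3.6). We absorb the bounded contributions of $p$ and $\frac a2\xi$ into $h$. We may thus assume $a=b=0$ and $\delta F=0$.

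*The nonlocal part.* Put $h_1=h-\tilde\ell\chi v^{-1}e_2$ and
$$\psi=v\,\partial_\vartheta^{-1}(\xi\cdot h_1)=v\,\partial_\vartheta^{-1}(\xi\cdot h)+\tilde\ell\chi\xi_1 .$$
Choose $\tilde\ell$ so that $\int\psi\,\partial_1G=0$. Then $|\tilde\ell|\le CR^{-2}$ and $|\psi|+|\nabla\psi|\le CR^{-2}\langle\xi\rangle^2$.

By (K2) and Lax–Milgram there is $f\in L^2(W_0)$ of norm $O(R^{-2})$, even in $\vartheta$, with $\operatorname{av}f=0$ and $\int\xi_1f=0$, such that
$$W_0f+\Delta^{-1}f=\psi+\text{const}\cdot\xi_1 .$$
Testing against $\partial_1G$ shows that the constant is zero. The equation bounds successively $\Delta^{-1}f$, $f$, $\nabla\Delta^{-1}f$ and $\nabla f$ pointwise, and gives $|f|+|\nabla f|\le CR^{-2}e^{-r^2/5}$. As in Lemma 4, $h_2=h_1+v^{-1}K*f$ is then bounded in $\mathcal V_-$.

*The local part.* The rotations $e^{\alpha\mathcal T}$ are isometries of $\mathcal V$. The rotation average of $h_2$ has the form $\beta\xi^\perp$ with $\|\beta\|_{\mathcal B}\le C$, and this defines $\beta$. On fields of zero average, $\mathcal T^{-1}=\frac1{2\pi}\int_0^{2\pi}\alpha e^{\alpha\mathcal T}d\alpha$ is bounded. Set
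$$\tilde\zeta=\mathcal T^{-1}(h_2-\beta\xi^\perp),\qquad \zeta=\tilde\zeta+\mathcal T^{-1}\big[(\tilde\zeta\cdot\nabla\log v)\xi^\perp\big].$$
The second summand is purely angular, so $\mathcal T\zeta+(\beta-\zeta\cdot\nabla\log v)\xi^\perp=h_2$. Also $\operatorname{av}(\xi\cdot\zeta)=0$.

Taking the scalar product with $\xi$ gives $v\,\xi\cdot\zeta=\psi-\Delta^{-1}f=W_0f$. This means $f=-\zeta\cdot\nabla G$, so (3.6) and the moment condition hold. ∎

We now solve (3.1)–(3.4) by a series $\mathbf U=\sum_{k\ge2}\eta^k\mathbf U_k$. The coefficient of $\eta^k$ expresses $L_k\mathbf U_k$ in terms of earlier coefficients, and Lemma 5 defines $\mathbf U_k$.

By Lemma 4, the $n$-linear Taylor coefficient of $\mathcal F$ has norm at most $C^n$. So $\sum\|\mathbf U_k\|\eta^k$ is majorized by the analytic solution $x=O(\eta^2)$ of $x=\sum_{n\ge2}C^n(\eta+x)^n$. We obtain an exact solution with
$$\|\mathbf U\|+\|D\mathbf U\|+\|D^2\mathbf U\|\le C|\eta|^2\qquad(|\eta|\le\eta_1). \tag{3.7}$$

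### 3.4. Proof of Proposition 3

For small real $\eta$, the map $\Phi$ is bi-Lipschitz. Put
$$\Omega^a=F\circ\Phi^{-1},\qquad \sigma=s\circ\Phi^{-1},\qquad \mathcal O=\Phi(B_R),\qquad \lambda=\frac1{2\pi}+\frac{\ell_1}{\varepsilon}.$$
By (3.2) the mass of $\Omega^a$ is $m(\infty)=1$. Equation (3.4) and parity give (2.2). Part (a) follows from (3.7) and $\eta^2\varpi\le C\min(\eta^2,\varepsilon^2\langle\xi\rangle^2)$.

**Part (b).** On $\mathcal O$, the $C^1$ field $V=K*\Omega^a+\mathcal E$ is divergence free. Its curl is $\Omega^a-\mathsf c$, where $\mathsf c$ is constant in space and $|\mathsf c|+|D\mathsf c|\le C\varepsilon^2$.

By (3.1), $\Phi$ conjugates the flow of $V$ to the rotation with angular velocity $v(1+\beta)$. Both flows preserve area, so $\det\nabla\Phi$ is radial on $B_R$. By (3.2) it equals $1$ there. Hence
$$(\nabla^\perp\sigma)\circ\Phi=\tfrac12\partial_\vartheta\Phi,\qquad V=-A(\sigma)\nabla^\perp\Omega^a,\qquad A:=-\frac{2v(1+\beta)}{F'} .$$
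We take $A_i=A(\sigma)$.

Removing the cutoff from $\mathcal E$ gives
$$U_i^a=\Gamma_iV_i+(\ell_i-\ell_1)X_i+O(\mathcal N)\quad\text{on }\mathcal O_i .$$
By (3.1), $\int_{\mathcal O}V\Omega^a=0$. By the oddness of $K$ and (2.2), $\sum\Gamma_i\int U_i^a\Omega_i^a=0$. Since $|\int X_2\Omega_2^a|\ge\frac12$, it follows that $\ell_2-\ell_1=O(\mathcal N)$. This proves (b).

**Part (c).** Stokes' theorem on $\Phi(B_r)$ gives $8\pi sv(1+\beta)(1+\mu)=m-4\pi\mathsf cs$. Combining this with (3.5), we find
$$A=W_0(Z)\,\frac{1+y-4\pi\mathsf c\,Z/(1-e^{-Z})}{1+p-Dy}\qquad(s\le R^2/4). \tag{3.8}$$
The fraction is $1+O(\eta^2)$, and its $\partial_s$, $D$ and $D\partial_s$ derivatives are $O(\eta^2)$. The functions $(\log W_0)'$ and $(1+s)(\log W_0)''$ are bounded. Finally,
$$|\sigma-s|+|D\sigma|+\langle\xi\rangle|\nabla(\sigma-s)|\le C\eta^2\langle\xi\rangle^2 .$$
These facts give (c).

We need one more derivative. We have $sy''=p'-2y'$. Differentiating (3.3) and using $\mu\in\mathcal B$ gives $|sp''|\le C(1+s)$. So (3.8) yields
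$$|(\log A)'|+|D(\log A)'|\le C,\qquad |s(\log A)''|\le C(1+s). \tag{3.9}$$

**Part (d).** Let $h=(D-\mathcal L)\Omega^a$. On $\mathcal O$ we have $\nabla\Omega^a=V^\perp/A(\sigma)$, and $\operatorname{curl}V$ is a function of $\sigma$. Therefore
$$h=(\text{a function of }\sigma)+F'(\sigma)\big[D\sigma-\tfrac12\xi\cdot\nabla\sigma+(\log A)'(\sigma)|\nabla\sigma|^2\big].$$
Composed with $\Phi$, the bracket equals
$$\Theta=\tfrac12\big(D\Phi+\tfrac12\Phi\big)\cdot(\partial_\vartheta\Phi)^\perp+\tfrac14(\log A)'|\partial_\vartheta\Phi|^2 .$$

The set $\Phi(B_r)$ has fixed area, and $\Omega^a$ is constant on its boundary. For $r<R$, the integrals over this set of $D\Omega^a$, $\Delta\Omega^a$ and $\operatorname{div}(\frac12\xi\Omega^a)$ are therefore $Dm$, $(1+\mu)sm''$ and $sm'$. By (3.5), $\operatorname{av}(h\circ\Phi)=0$. Hence $h\circ\Phi=F'(\Theta-\operatorname{av}\Theta)$.

Define
$$Y\circ\Phi=-2\chi(2\xi)\,\partial_\vartheta^{-1}(\Theta-\operatorname{av}\Theta).$$
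Then $\{Y,\Omega^a\}=\chi(2\Phi^{-1})h$. The terms of $\Theta$ that do not contain $\zeta$ are radial, so (3.7) and (3.9) give the bounds on $Y$. The remainder $(1-\chi(2\Phi^{-1}))h$ is supported in $r\ge R/3$, and by (a) it has the stated form. ∎

## 4. Stability

Let $t_0=\nu^{59}$, so that $\varepsilon(t_0)=\nu^{30}$. Define $\theta$ by $\theta(t_0)=t_0/2\pi$ and the condition $\int e_2\cdot U_1[\Omega,\dot\theta]\,\Omega_1=0$. This is the ordinary differential equation
$$\dot\theta\,(\Gamma_2+\varepsilon\Gamma M_1)=\Gamma_2\iint e_2\cdot K(e_1+\varepsilon(\xi-\xi'))\,\Omega_1(\xi)\Omega_2(\xi'). \tag{4.1}$$
It can be solved as long as the bracket on the left stays away from zero. Note that $\theta$ does not depend on $R$.

**Proposition 6.** There are $\eta_0,\nu_0>0$ such that, if
$$\nu\le\nu_0,\qquad 10^5\log(1/\nu)\le R^2\le1/\nu,\qquad \nu^{30}\le\varepsilon\le\eta_0/R,$$
then $\|\Omega_i-\Omega_i^a\|_{L^1}\le C\nu$ and $|\dot\theta-\lambda^R(\varepsilon)|\le C\nu\varepsilon$.

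We choose $\eta_0$ small first, and then $\nu_0\le\eta_0^2$. The constants in this section depend on neither. Note that $\mathcal N\le\nu^{1000}$.

### 4.1. The weight

Put $\Lambda=\nu^{-20}\varepsilon^{-3}\le\nu^{-110}$ and
$$W_i=\min(A_i,\Lambda)\ \text{ on }\mathcal O_i,\qquad W_i=\Lambda\max(1,\nu^2r)^8\ \text{ elsewhere}.$$
By (c), $A_i\ge ce^{r^2/5}$. So the inner region $\mathcal I_i=\{A_i<\Lambda\}$ is compactly contained in $B_{R/2}$, and $W_i$ is locally Lipschitz. Moreover
$$c\langle\xi\rangle^8\le W_i\le\Lambda\langle\xi\rangle^8,\qquad \int_{\mathcal O_i}\frac{\langle\xi\rangle^{10}}{W_i}\le C,\qquad \int_{\mathbb R^2\setminus\mathcal I_i}\frac{\langle\xi\rangle^4}{W_i}\le C\nu^8 . \tag{4.2}$$

**Lemma 7.** If $\eta_0,\nu_0$ are small, $W=W_i$ and $\int f=0$, then
$$J_W[f]\ge c\int Wf^2-C\Big|\int\xi f\Big|^2,\qquad \mathfrak D_W[f]\ge c\int W(f^2+|\nabla f|^2)-C\Big|\int\xi f\Big|^2 .$$

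*Proof.* Outside $\mathcal I_i$ we have $DW=-\frac32W$, $\xi\cdot\nabla W\ge0$ and $|\nabla W|\le8\nu^2W$. In $\mathcal I_i$, for $r$ larger than a fixed $r_0$, part (c) bounds the integrand of $\mathfrak D_W$ from below by
$$W\big(|\nabla f|^2-0.51\,r|f||\nabla f|+0.12\,r^2f^2\big)\ge cW(|\nabla f|^2+r^2f^2).$$
So the integrand is nonnegative outside $B_{r_0}$, and
$$\mathfrak D_W[f]\ge c\int W(f^2+|\nabla f|^2)-C\int_{B_{r_0}}f^2 . \tag{4.3}$$

Suppose the second inequality fails. Then there are parameters $\eta_n,\nu_n\to0$, with weights $W_n$, and mean-zero functions $f_n$ such that
$$\int W_n(f_n^2+|\nabla f_n|^2)=1,\qquad \mathfrak D_{W_n}[f_n]+n\Big|\int\xi f_n\Big|^2\le\frac1n .$$
By (c), $(W_n,\nabla W_n,DW_n)\to(W_0,\nabla W_0,0)$ locally uniformly. A subsequence of $f_n$ converges to some $f$, weakly in $H^1$ and strongly in $L^2_{\rm loc}$. By (4.2) and (4.3), $f$ has zero mass and zero first moments.

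Lower semicontinuity on balls shows that $f$ lies in the domain of $\mathfrak D_{W_0}$ and that $\mathfrak D_{W_0}[f]\le0$. By (K2), $f=0$. This contradicts (4.3).

For the first inequality, argue in the same way with $\int W_nf_n^2=1$. The form $\int f\Delta^{-1}f$ is Hilbert–Schmidt on $L^2(\langle\xi\rangle^8)$. So the weak limit satisfies $\int W_0f^2\le1\le-\int f\Delta^{-1}f$, which contradicts (K2). ∎

### 4.2. Proof of Proposition 6

Let $f_i=\Omega_i-\Omega_i^a$, which has zero mass. Write
$$\|f\|^2=\sum_i\int W_if_i^2,\qquad \|f\|_*^2=\|f\|^2+\|\nabla f\|^2,\qquad (a,b)=\sum_i\Gamma_i\int a_ib_i .$$
By (K1) and (a), $\|f(t_0)\|^2\le C\Lambda\varepsilon^4=C\nu^{10}$. We work on a maximal time interval on which $\|f\|\le\eta_0\nu$.

**Moments and phase.** By (4.1), $(D+\frac12)\int\xi_2\Omega_1=0$. Both $\Omega$ and $\Omega^a$ satisfy (2.2). Hence
$$\Big|\int\xi f_i\Big|\le C\varepsilon\|f\|+C\nu^{60}. \tag{4.4}$$
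By (b), the pair $(\Omega^a,\lambda)$ satisfies (4.1) up to $O(\mathcal N/\varepsilon)$. Subtracting and using (2.3), we get
$$|\dot\theta-\lambda|\le C\varepsilon\|f\|+C\mathcal N/\varepsilon\le C\eta_0\nu\varepsilon. \tag{4.5}$$

**The perturbation equation.** Put $q=\varepsilon(\dot\theta-\lambda)$ and
$$\phi_i=\Gamma_i\Delta^{-1}f_i+\Gamma_j(\Delta^{-1}f_j)(\cdot+\kappa_ie_1/\varepsilon),\qquad H_i=\Gamma_iW_if_i+\phi_i,$$
$$\Xi_i=U_i^a\cdot\nabla f_i+\{\phi_i,\Omega_i^a\},\qquad S_i=U_i^a+\Gamma_iW_i\nabla^\perp\Omega_i^a .$$
We have $\|\phi\|_{L^\infty}\le C\|f\|$ and $\|\nabla\phi\|_{L^\infty}\le C\|f\|_{L^1\cap L^4}\le C\|f\|_*$. By (2.1) and (d),
$$(D-\mathcal L)f=-\{Y,\Omega^a\}-\frac1\nu\Xi+\frac q\nu X\cdot\nabla\Omega^a-\frac1\nu(\nabla^\perp\phi-qX)\cdot\nabla f-\mathrm{res}, \tag{4.6}$$
where $\mathrm{res}=g_0+\operatorname{div}g_1+\nu^{-1}U^a\cdot\nabla\Omega^a$.

By (a) and (b), $|S_i|\le C\mathcal N$ on $\mathcal I_i$ and $|S_i|\le C\langle\xi\rangle$ elsewhere. Outside $\mathcal I_i$, the gradient of $W_i$ is radial, and the radial components of $U_i^a$ and $X_i$ are bounded. Together with (b), (c) and (4.2), this gives
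$$\int\langle\xi\rangle|S_i||f_i|\le C\nu^4\|f\|,\qquad |U_i^a\cdot\nabla W_i|\le C\nu^2W_i,\qquad |X_i\cdot\nabla W_i|\le CRW_i . \tag{4.7}$$

**The corrected energy.** Define
$$\mathcal Q=\tfrac12(H,f)+\nu(Y,f).$$
By Lemma 7, (2.3), (4.2) and (4.4),
$$c\|f\|^2-C\eta_0^4\nu^2\le\mathcal Q\le C\|f\|^2+C\eta_0^4\nu^2 . \tag{4.8}$$
The computations below are legitimate because $f$ is Lipschitz with rapid decay, so (4.6) can be tested against $H$ and $Y$.

Let $\tilde f=\Gamma_1f_1+\Gamma_2f_2(\cdot+e_1/\varepsilon)$, so that $(\phi,f)=\int\tilde f\Delta^{-1}\tilde f$. The operator $D-\mathcal L$ commutes with translation by $e_1/\varepsilon$. Since $\int\tilde f=0$,
$$\int\Delta^{-1}\tilde f\;\mathcal L\tilde f=\int\tilde f^2=\sum_i\Gamma_i^2\int f_i^2+O(\varepsilon^4\|f\|^2).$$
It follows that
$$D\mathcal Q=-\sum_i\Gamma_i^2\mathfrak D_{W_i}[f_i]+O(\varepsilon^4\|f\|^2)+\nu(DY,f)+\nu(Y,\mathcal Lf)+\big(H+\nu Y,(D-\mathcal L)f\big).$$
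By (d) and (4.2), $\nu(DY,f)+\nu(Y,\mathcal Lf)=O(\eta_0^2\nu\|f\|_*)$. We insert (4.6) in the last term and estimate each contribution.

*Linear transport.* Integration by parts and (4.7) give
$$(H,\Xi)=-\tfrac12\sum_i\Gamma_i^2\int f_i^2\,U_i^a\cdot\nabla W_i-(f,S\cdot\nabla\phi)=O(\nu^2\|f\|_*^2).$$

*The forcing.* We have $(Y,\{Y,\Omega^a\})=0$ and
$$(H,\{Y,\Omega^a\})+(Y,\Xi)=-(f,S\cdot\nabla Y)=O(\nu^2\|f\|).$$
This cancellation is the reason for the term $\nu(Y,f)$ in $\mathcal Q$.

*Modulation.* The fields $X_i$ represent one rigid motion, so $X\cdot\nabla$ commutes with $\Delta^{-1}$. Hence $(\phi,X\cdot\nabla\Omega^a)=(f,X^\perp\cdot U^a)$, and
$$(H,X\cdot\nabla\Omega^a)=(f,X^\perp\cdot S)=O(\nu^4\|f\|).$$
Next, $X_i=\nabla^\perp\hat X_i$ with $\hat X_i=\kappa_i\Gamma_j\xi_1+\frac12\varepsilon\Gamma r^2$. By (d),
$$(Y,X\cdot\nabla\Omega^a)=-(\hat X,\{Y,\Omega^a\})=-(\hat X,(D-\mathcal L)\Omega^a)+O(\mathcal N).$$
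In terms of the moments of $\Omega^a$,
$$(\hat X,(D-\mathcal L)\Omega^a)=(D+\tfrac12)\Big[\Gamma_1\Gamma_2(M_1-M_2)+\tfrac12\varepsilon\Gamma(\Gamma_1I_1+\Gamma_2I_2)\Big],$$
and this vanishes by (2.2).

*Nonlinear terms.* We have $\int\phi\{\phi,f\}=0$. Integrating the terms containing $X$ by parts and using (4.7) and (4.5), we obtain
$$\nu^{-1}\big|(H,(\nabla^\perp\phi-qX)\cdot\nabla f)\big|\le C\nu^{-1}(\|f\|+R|q|)\|f\|_*^2\le C\eta_0\|f\|_*^2 .$$
Also
$$\big|(Y,(\nabla^\perp\phi-qX)\cdot\nabla f)\big|\le C\eta_0^2(\|f\|_*+\nu)\|f\|_* .$$

*The residual.* By (a), (b) and (d), it contributes $O(\nu^{100}(1+\|f\|_*))$.

Combining these estimates with Lemma 7 and (4.4), we find
$$D\mathcal Q+c\|f\|_*^2\le C\eta_0\|f\|_*^2+C\eta_0^2\nu\|f\|_*+C\nu^{100}.$$
For small $\eta_0$, (4.8) then gives $D\mathcal Q+c\mathcal Q\le C\eta_0^4\nu^2$. Thus $\|f\|\le C\eta_0^2\nu\le\frac12\eta_0\nu$, and the bracket in (4.1) stays close to $\Gamma_2$. The maximal interval is therefore the whole stated range. With (4.5), this proves the proposition. ∎

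## 5. Proof of Theorem 1

It remains to replace $\lambda^R$ by a single series.

Let $R\ge R_*$ with $R_*$ large, and let $R\le R'\le2R$. Apply Proposition 6 to both $R$ and $R'$ with the auxiliary viscosity $e^{-R^2/10^5}$. Since $\theta$ does not depend on $R$,
$$|\lambda^R-\lambda^{R'}|\le Ce^{-R^2/10^5}\quad\text{on }\Big[\frac{\eta_0}{8R},\frac{\eta_0}{4R}\Big].$$
The difference is holomorphic and bounded for $|\varepsilon|<\eta_0/(2R)$. By the two-constants theorem it is $O(e^{-aR^2})$ for $|\varepsilon|\le\eta_0/(4R)$, with a fixed $a\in(0,10^{-5}]$. So the Taylor coefficients satisfy
$$|\lambda^R_k-\lambda^{R'}_k|\le Ce^{-aR^2}(4R/\eta_0)^k .$$

Summing dyadically shows that $b_k=\lim_{R\to\infty}\lambda_k^R$ exists, and that
$$|b_k-\lambda_k^R|\le Ce^{-aR^2}(4R/\eta_0)^k\qquad(k\le aR^2).$$
Take $R=R_k:=\max(R_*,\sqrt{k/a})$ and use Cauchy's estimate for $\lambda^R_k$. This gives $|b_k|\le C(4R_k/\eta_0)^k$, which is the Gevrey bound.

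For $n\le aR^2$ and $0<\varepsilon\le\eta_0/(12R)$ we deduce
$$\Big|\lambda^R(\varepsilon)-\sum_{k\le n}b_k\varepsilon^k\Big|\le C(e^{-aR^2}+12^{-n}),\qquad \sum_{l\le k\le n}|b_k|\varepsilon^k\le C_l\,\varepsilon^l . \tag{5.1}$$

For $\Omega_1=\Omega_2=G$, the double integral in (4.1) equals $\frac1{2\pi}(1-e^{-1/(8\varepsilon^2)})$. By (a), (b) and (2.3), $\lambda^R=\frac1{2\pi}+O(\varepsilon^3+\mathcal N/\varepsilon)$. Take $\varepsilon=\eta_0/(12R)$ and $n=\lfloor aR^2\rfloor$ in (5.1), and let $R\to\infty$. This gives $b_0=\frac1{2\pi}$ and $b_1=b_2=0$.

Now fix a small $\nu$, and take $R^2=\frac2a\log(1/\nu)$ and $n=\lceil\log(1/\nu)\rceil$. The condition $\varepsilon\le\eta_0/(12R)$ becomes $\nu t\le c/\log(1/\nu)$. Changing $\theta$ by $O(\varepsilon^3)$ changes the left side of $(*)$ by $O(\varepsilon^2)$.

For $t\le1$, (5.1) gives $|\theta_\nu-t/2\pi|\le C\varepsilon^3$. So $(*)$ follows from (K1).

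For $t\ge1$ we have $\nu\le\varepsilon^2$. Proposition 6 and (a) give $\|\Omega_i-G\|_{L^1}\le C\varepsilon^2$. Proposition 6 and (5.1) give
$$|\theta(t)-\theta_\nu(t)|\le C\varepsilon(t_0)^3+Ct(\nu\varepsilon+\nu^2)\le C\varepsilon^3 .$$
This proves Theorem 1. ∎

If $t\le\nu^{-1+\delta}$, then $t\varepsilon^l\le\varepsilon^3$ for some $l=l(\delta)$. By (5.1), the terms with $k\ge l$ may then be dropped from $\dot\theta_\nu$. This recovers the theorem of [ZZ].

## 6. Proof of Theorem 2

Let $\Gamma_2=-1$, $\mathbb H=\{x_1>0\}$ and $x^\sharp=(-x_1,x_2)$. By uniqueness, $w$ is odd in $x_1$. By the maximum principle, $\omega=w1_{\mathbb H}$ satisfies $0\le\omega\le\rho_1$. Put
$$E[\omega]=\frac1{4\pi}\iint\log\frac{|x-y^\sharp|}{|x-y|}\,\omega(x)\omega(y),\qquad L=\log\frac1\varepsilon,\qquad E_0=-\frac12\int G\Delta^{-1}G .$$

The energy identity and (K3) give
$$\frac{dE}{dt}=-\nu\|\omega\|_{L^2}^2\ge-\nu\|G_\varepsilon\|_{L^2}^2=-\frac1{8\pi t}.$$
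So $E-L/4\pi$ is nondecreasing. By (K1) and (2.3), it tends to $E_0$ as $t\to0$. Hence at every time
$$\int(\omega-a)_+\le\int(G_\varepsilon-a)_+\ \ (a\ge0),\qquad \int x_1\omega=\frac12,\qquad E[\omega]\ge\frac L{4\pi}+E_0 . \tag{6.1}$$

The next lemma shows that these three conditions control the shape of the vortex.

**Lemma 8.** There is $\delta_0>0$ with the following property. Let $\varepsilon\le\delta_0$, and let $\omega\ge0$ vanish outside $\mathbb H$ and satisfy (6.1). Write $x=\bar x+\varepsilon\xi$, $\alpha=2\bar x_1$ and $\varepsilon^2\omega(x)=\Omega(\xi)=(G+f)(\xi)$. Suppose that
$$\|f\|_{L^1}\le\delta_0,\qquad |\alpha-1|\le\varepsilon,\qquad \int f\nabla G=0 .$$
Then, with $d=\min(1,\varepsilon r)$ and $r_\varepsilon=1/(4\varepsilon)$,
$$\int d^n|f|\le C\varepsilon^{2+n}\ \ (n=0,1,2),\qquad |\alpha-1|\le C\varepsilon^3,\qquad \Big|\int f\Big|+\int_{r>r_\varepsilon}|x_1f|\le C\varepsilon^4 .$$

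*Proof.* In this proof integrals are taken in $\xi$, and primes on radial functions denote $\partial_r$.

**Step 1: a deficit functional.** Let $\Upsilon=\Delta^{-1}G$ and
$$T(r)=\int_r^\infty\Upsilon'(\varrho)\min(1,r_\varepsilon/\varrho)\,d\varrho,\qquad \mathfrak m(r)=-\int_{|\xi|<r}f .$$
On $r\le r_\varepsilon$, $T+\Upsilon$ is a constant equal to $L/2\pi+O(1)$. Elsewhere $T$ is bounded. Define
$$B=-\int Tf=\int_0^\infty|T'|\mathfrak m\,dr,\qquad P=\frac1{2\pi\alpha}\int_{r>r_\varepsilon}x_1\Omega,\qquad N^2=B+P .$$

The first condition in (6.1) gives $\Omega\le\frac1{4\pi}$ and $\int f\le0$. At the level $G(r)$, it can be rewritten as
$$\mathfrak m(r)\ge\int_{|\xi|<r}(G(r)-\Omega)_++\int_{|\xi|>r}(\Omega-G(r))_+\ge0 .$$
Define a nonincreasing function $\mathcal W\ge1$ by $\mathcal W(G(r))=T'/G'=W_0\min(1,r_\varepsilon/r)$. Integrating the last inequality against $|T'|$ gives
$$B\ge\int\!\!\int_{G(\xi)}^{\Omega(\xi)}(\Omega(\xi)-a)\mathcal W(a)\,da\,d\xi\ge\frac12\int\mathcal W(\max(G,\Omega))f^2 . \tag{6.2}$$
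In particular, $\int f^2+\int e^{r^2/5}f_-^2\le CN^2$. Since $|f|=f+2f_-$ and $\int f\le0$,
$$\mathfrak t(r):=\int_{|\xi|>r}|f|\le\mathfrak m(r)+CNe^{-r^2/10},\qquad \|f\|_{L^1}\le CN . \tag{6.3}$$

**Step 2: tails.** As $-f\le G$, we have $\mathfrak m(r)\le\mathfrak m(\varrho)+e^{-\varrho^2/4}$ for $\varrho<r$. Average this over $\varrho\in[\varepsilon^{-1/4},\varepsilon^{-1/2}]$ with weight $|T'|$. We get $\mathfrak m(r)\le CN^2/L+C\varepsilon^{10}$ for $r\ge\varepsilon^{-1/2}$.

For $n=1,2$ we have $\int d^n|f|=\int_0^{1/\varepsilon}n\varepsilon^nr^{n-1}\mathfrak t\,dr$. Also $\varepsilon^nr^{n-1}\le C\varepsilon^{1/2}|T'|$ for $1\le r\le\varepsilon^{-1/2}$. Hence
$$\Big|\int f\Big|\le C\Big(\frac{N^2}L+\varepsilon^{10}\Big),\qquad \int d^n|f|\le C\Big(\frac{N^2}L+\varepsilon^nN+\varepsilon^{10}\Big). \tag{6.4}$$
The second condition in (6.1) says $\int x_1f=(1-\alpha)/2$. Therefore
$$|\alpha-1|\le C(N^2+\varepsilon N+\varepsilon^{10}). \tag{6.5}$$

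It now suffices to prove $N\le C\varepsilon^2$. If this fails for every $\delta_0$ and $C$, there is a sequence along which $\varepsilon\to0$, $\|f\|_{L^1}\to0$ and $\varepsilon^2=o(N)$. By (6.4), (6.5) and $|\alpha-1|\le\varepsilon$,
$$\Big|\int f\Big|+L\Big(\int f\Big)^2+\int d^2|f|+(\alpha-1)^2=o(N^2). \tag{6.6}$$

Put $b=1+T(0)-T+|x_1|1_{r>r_\varepsilon}$. For $4\le\varrho\le r_\varepsilon$, monotonicity gives $\mathfrak t(\varrho)\le C\int_{\varrho/2}^\varrho|T'|\mathfrak t\,dr$. Integration by parts and (6.3) then yield
$$\int_{r>\varrho}b|f|\le C\big(N^2\log\varrho+Ne^{-\varrho^2/50}\big),\qquad \int b|f|\le C(N+N^2). \tag{6.7}$$

**Step 3: expansion of the energy.** Outside $\mathbb H$ we have $f=-G$, which contributes only exponentially small terms. Thus
$$E[\omega]=\frac{L+\log\alpha}{4\pi}+E_0+\int\psi f+\frac1{4\pi}\iint_{\mathbb H\times\mathbb H}(L+k)f(\xi)f(\xi')+o(N^2),$$
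where $y=\bar x+\varepsilon\xi'$ and
$$\psi=\Upsilon(\xi+\alpha e_1/\varepsilon)-\Upsilon(\xi),\qquad k=\log\frac{|x-y^\sharp|}{|\xi-\xi'|}.$$

We Taylor expand $\psi$ for $r\le r_\varepsilon$, and note that it is bounded on the rest of $\mathbb H$. This gives, on $\mathbb H$ and for some bounded constant $c_\varepsilon$,
$$\psi=T+c_\varepsilon+\frac{x_1}{2\pi\alpha}1_{r\le r_\varepsilon}+O(d^2+\varepsilon^{10}).$$
Hence $\int\psi f=-N^2+\frac{1-\alpha}{4\pi\alpha}+o(N^2)$. Since $\log\alpha+\frac{1-\alpha}\alpha=O((\alpha-1)^2)$, the energy inequality in (6.1) and (6.6) imply
$$(1-o(1))N^2\le\frac1{4\pi}\iint_{\mathbb H\times\mathbb H}k\,f(\xi)f(\xi'). \tag{6.8}$$

**Step 4: passage to the limit.** On $\mathbb H\times\mathbb H$,
$$|k|\le C\big(\log_+|\xi-\xi'|^{-1}+b(\xi)+b(\xi')\big).$$
This is clear if both points lie in $r\le r_\varepsilon$. Otherwise $b(\xi)+b(\xi')\ge cL$, and we use $L+k=\frac12\log(1+4x_1y_1/|x-y|^2)$.

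So (6.8) gives $N^2\le C\|f\|_{L^1}(N+N^2)$, and therefore $N\to0$. Along a subsequence, $f/N$ converges weakly in $L^2$ to some $g$. By (6.7), $b|f|/N$ is tight. Hence $\int g=0$ and $\int g\nabla G=0$.

We may assume $f\to0$ almost everywhere. Then $\mathcal W(\max(G,\Omega))$ converges to $W_0$ almost everywhere and is bounded by $W_0$. So (6.2) gives $\int W_0g^2\le2$.

On compact sets, $k+\log|\xi-\xi'|\to0$ uniformly, and the logarithmic kernel is Hilbert–Schmidt. By tightness, (6.8) gives $-\int g\Delta^{-1}g\ge2$. Thus $g\ne0$ and $J_{W_0}[g]\le0$.

The functions $\partial_1G,\partial_2G$ lie in the kernel of $J_{W_0}$, so (K2) forces $g$ into their span. This contradicts $\int g\nabla G=0$. ∎

### The shape

The function
$$e(t)=\inf_{\theta\in\mathbb R}\|\omega(t)-G_\varepsilon(\cdot-\mathcal R_\theta z_1)\|_{L^1}$$
is continuous, and it tends to $0$ as $t\to0$.

Suppose $e(t)$ and $\varepsilon$ are below a small absolute constant. By the implicit function theorem, we can move a nearly optimal centre by $O(\varepsilon e(t))$ so that $\int f\nabla G=0$. Lemma 8 then gives $e(t)\le C\varepsilon^2$. By continuity, this bound holds for all $\nu t\le c$.

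Finally, move $\bar x$ by $O(\varepsilon^3)$ onto the line $x_1=\frac12$. The estimates of Lemma 8 persist, and now $\int x_1f=0$.

### The speed

Let $\varphi(x)=x_2\chi_0(|x-z_1|)$, where $\chi_0$ is smooth, equals $1$ on $[0,\frac18]$ and vanishes on $[\frac15,\infty)$. Define $\theta(t)$ by
$$\int\varphi(x+\theta e_2)\,\omega(t,x)\,dx=0 .$$
By Lemma 8, this integral is $O(\varepsilon^3)$ at $\theta=-\bar x_2$. Its $\theta$-derivative is $1+O(\varepsilon^4)$ within distance $\frac1{16}$ of that point. So there is a unique nearby root $\theta=-\bar x_2+O(\varepsilon^3)$. It is $C^1$ in $t$, tends to $0$ as $t\to0$, and satisfies $(*)$.

Differentiate the defining relation in $t$. The viscous term is $O(\varepsilon^4)$, because the mass of $\omega$ in $|x-\bar x|\ge\frac1{16}$ is $O(\varepsilon^4)$. The self-interaction is also $O(\varepsilon^4)$, because its symmetrized kernel is bounded and vanishes when both points are near $\bar x$. Thus
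$$\dot\theta=\iint\nabla\varphi(x+\theta e_2)\cdot K(x-y^\sharp)\,\omega(x)\omega(y)+O(\varepsilon^4).$$

On $\mathbb H\times\mathbb H$ this kernel is bounded. It equals
$$\tfrac1{2\pi}(2-x_1-y_1)+O\big(\varkappa(x)+\varkappa(y)\big),\qquad \varkappa=d^2+x_11_{r>r_\varepsilon}.$$
By the mean value property, the term with two Gaussians is $\frac1{2\pi}$ up to an exponentially small error. By Lemma 8 and $\int x_1f=0$, every term containing $f$ is $O(\varepsilon^4)$. Hence $|\dot\theta-\frac1{2\pi}|\le C\varepsilon^4$, which completes the proof of Theorem 2. ∎
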